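\documentclass[12pt]{article}

\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}

\title{Counting $d$-polytopes with $d+k$ vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle
\begin{abstract}
We determine the growth rate of the number $c(n,d)$ of combinatorial
types of $d$-polytopes with $n$ vertices, both when $n-d$ is fixed and
when $d$ is fixed. Fusy counted the polytopes with $d+3$ vertices. For
every fixed $k\geq 4$ we show that
$c(d+k,d)=d^{(k-1)(k-3)d}e^{O(d)}$. For every fixed $d\geq 4$ we show
that $c(n,d)=n^{(d+1)(\lfloor d/2\rfloor-1)n+o(n)}$. This improves the
lower bound of Padrol, Philippe and Santos and the upper bound of
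Goodman, Pollack and Alon, and closes the gap between their exponents.
Both estimates also hold for simplicial polytopes. Finally, we find
$\ln c(n,d)$ up to an absolute constant factor whenever $d\geq 4$ and
$n\geq d+4$.
\end{abstract}

\section{Introduction}
A \emph{$d$-polytope} is the convex hull of finitely many points that
affinely span $\R^d$. Two polytopes have the same \emph{combinatorial
type} if some bijection between their vertices carries the facets of
one to the facets of the other. We write $c(n,d)$ for the number of
types of $d$-polytopes with $n$ vertices, and $\ell(n,d)$ for the number
of types with vertices labelled by $[n]=\{1,\ldots,n\}$. Thus
$\ell(n,d)/n!\leq c(n,d)\leq\ell(n,d)$. The subscript $s$ restricts
these numbers to simplicial polytopes.

This article is about the growth of $c(n,d)$ beyond the classical cases
$n\leq d+3$ and $d\leq 3$. After work of Perles~\cite{grunbaum} and
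Lloyd~\cite{lloyd}, Fusy~\cite{fusy} obtained the generating function of
the numbers $c(d+3,d)$, and deduced that they are asymptotic to a
constant times $\gamma^d/d$, with $\gamma\approx 2.839$. With one more
vertex, Mn\"ev's universality theorem~\cite{mnev} leaves little hope for
an exact formula, and the growth is superexponential~\cite{shemer,alon}.

In fixed dimension $d\geq 4$, the best known estimates were
\begin{equation}\label{eq:old}
(n!)^{d-2-o(1)}\leq \ell(n,d)\leq (n!)^{d^2+o(1)}.
\end{equation}
The upper bound was proved in 1986 by Goodman and Pollack~\cite{gp} for
simplicial polytopes and by Alon~\cite{alon} in general. The lower bound
is due to Padrol, Philippe and Santos~\cite{pps}, who improved
constructions of Shemer~\cite{shemer}, Alon~\cite{alon} and
Padrol~\cite{padrol}.

Our main result gives the exact exponent in both directions. Error terms
$O(\cdot)$ may have either sign.

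\begin{theorem}\label{theo:main}
\emph{(i)} For every fixed $k\geq 4$, as $d\to\infty$,
$$c(d+k,d)=d^{(k-1)(k-3)d}\,e^{O(d)}.$$
\emph{(ii)} For every fixed $d\geq 4$, as $n\to\infty$,
$$c(n,d)=n^{(d+1)(\lfloor d/2\rfloor-1)n}\,e^{O(n\ln\ln n)}.$$
The same estimates hold for $c_s$. Multiplied by the factorial of the
number of vertices, they hold for $\ell$ and $\ell_s$.
\end{theorem}

For example, there are $d^{3d}e^{O(d)}$ types of $d$-polytopes with $d+4$
vertices, and $n^{5n+o(n)}$ types of $4$-polytopes with $n$ vertices. The
exponents vanish at $k=3$ and at $d=3$, where the growth is exponential.
In the notation of~(\ref{eq:old}), the true exponent of $n!$ is
$(d+1)\lfloor d/2\rfloor-d$:
\begin{center}
\begin{tabular}{l|ccccc}
$d$&4&5&6&7&8\\ \hline
previous lower bound&2&3&4&5&6\\
Theorem~\ref{theo:main}&6&7&15&17&28\\
previous upper bound&16&25&36&49&64
\end{tabular}
\end{center}

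In part~(ii) both bounds are new. In part~(i) the upper bound is the
order type bound of~\cite{gp,alon}, transported by Gale duality, and the
new point is that polytopes attain it. The earlier lower bounds that we
know of are $\ell(d+k,d)\geq d^{(k-1)d/2-o(d)}$ from~\cite{padrol}, and
what Lawrence's construction~\cite[Sect.~6.6]{ziegler} gives when it is
applied to order types. As that construction doubles the number of
points, it yields about the square root of the true count.

In Section~\ref{sec:range} we let both parameters vary.

\begin{theorem}\label{theo:range}
There are absolute constants $C_1,C_2>0$ such that, whenever
$\mu:=\min(d,n-d)\geq 4$,
$$C_1\,\mu^2n\ln(n/\mu)\leq\ln c(n,d)\leq C_2\,\mu^2n\ln(n/\mu).$$
Moreover, if $4\leq k=o(n)$, then
$\ln c(n,n-k)\sim(k-1)(k-3)\,n\ln(n/k)$.
\end{theorem}

The upper bounds here again follow from the method of~\cite{gp,alon}. We
do not determine the exponential factor in Theorem~\ref{theo:main}(i),
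nor the leading constant in Theorem~\ref{theo:range} when $d\to\infty$
and $(n-d)/n$ stays away from $0$.

\paragraph{Overview of the proof of Theorem~\ref{theo:main}.}
Part~(i) is treated in Section~\ref{sec:few}. We perturb the vectors
$e_a-e_b$ attached to the arcs of a directed graph. In the resulting Gale
diagram, each long directed cycle records the sign of a sum of
perturbations.

For part~(ii), put $h=\lfloor d/2\rfloor$. The number of labelled types
is about $n^{h}\cdot(n^{h-1})^d$ per vertex, and both factors are visible
in both halves of the proof. In Section~\ref{sec:lower} we cut a product
of $h$ polygons (one is replaced by a $3$-polytope if $d$ is odd). Each
cut has about $n^h$ rough positions, and then $d$ fine parameters with
about $n^{h-1}$ distinguishable values each.

For the upper bound, Section~\ref{sec:method} shows that a type is
almost determined by at most $dn$ equations, each attached to a facet. In
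Section~\ref{sec:enum} we give each equation an address among about $n^h$
possibilities, read off from a small sample of the vertices. The
equations are unordered, so this costs $n^{h-1}$ per equation. Only then
do we locate the vertices with respect to the chosen addresses, which
costs $n^h$ per vertex. This step builds on the random sampling of
Clarkson and Shor~\cite{cs} and on Matou\v{s}ek's shallow
cuttings~\cite{shallow}.

\section{Labelled polytopes and Gale diagrams}
\subsection{Flags and realizations}\label{sec:flags}
We identify a face with the set of labels of its vertices, and a labelled
type $P$ with its family of facets. A \emph{realization} of $P$ is a
sequence $x=(x_1,\ldots,x_n)\in(\R^d)^n$ listing the vertices of a
polytope of type $P$. A \emph{flag} is a maximal chain of faces. We use
two standard facts, see~\cite{grunbaum,ziegler}.

\begin{description}
\item[F1:] In a flag, each nonempty proper face can be exchanged for
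exactly one other face, and any two flags are connected by such
exchanges. In particular, automorphisms act freely on flags.
\item[F2:] For fixed $d$, a polytope of dimension at most $d$ with at
most $N$ vertices, or at most $N$ facets, has
$O(N^{\lfloor d/2\rfloor})$ flags.
\end{description}
F2 follows from the Upper Bound Theorem, because pulling the vertices
makes a polytope simplicial and does not decrease its number of flags.

\begin{lemma}\label{lem:recognize}
Let $P$ be a labelled type of $d$-polytopes and let $x\in(\R^d)^n$.
Suppose that for each facet $G$ of $P$ some hyperplane contains the $x_i$
with $i\in G$ and has all other $x_i$ strictly on one side. Then $x$
realizes $P$.
\end{lemma}
\noindent\emph{Proof:} Represent each face of $\mathrm{conv}(x)$ by the
labels of the points on it. These sets include $[n]$ and the facets of
$P$, and they are closed under intersection. So they include all faces of
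$P$. Hence $\mathrm{conv}(x)$ has dimension $d$, and every flag of $P$ is
a flag of $\mathrm{conv}(x)$. By F1 for $P$, this set of flags is closed
under exchanges. By F1 for $\mathrm{conv}(x)$, it contains all flags.
$\Box$

\subsection{Gale diagrams}
We need Gale duality in the following form~\cite[Chap.~6]{ziegler}. Let
$n=d+k$. A \emph{positive circuit} of a family of vectors is a minimal
linearly dependent subfamily whose dependence has positive coefficients.

\begin{description}
\item[G1:] A labelled $d$-polytope with $n$ vertices has a Gale diagram
of $n$ vectors spanning $\R^{k-1}$, whose positive circuits are the
complements of the facets. So the signs of the maximal minors of the
diagram determine the type.
\item[G2:] Any $n$ vectors of $\R^{k-1}$, at least two of which lie in
each open linear half-space, form a Gale diagram of such a polytope. It
is simplicial if the vectors are in general position.
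\end{description}

\subsection{Systems of polynomials}
Consider real polynomials of degree at most $\delta$ in $D$ variables.
\begin{description}
\item[B1:] Any $N$ of them have at most $(50\delta(1+N/D))^D$ sign
patterns in $\{+,0,-\}^N$ (Warren, Pollack and Roy,
see~\cite[Thm.~6.2.1]{matousek}).
\item[B2:] The common real zero set of any number of them has at most
$(2\delta)^D$ connected components~\cite{milnor}.
\item[B3:] The intersection of an irreducible variety
$V\subset\mathbf{C}^D$ with the zero set of one of them has irreducible
components of total degree at most $\delta\deg V$ (B\'ezout's inequality,
see~\cite{heintz}).
\end{description}

\section{Enumeration of polytopes with few vertices}\label{sec:few}
\subsection{The polytopes associated with a directed graph}
Let $k\geq 4$. Let $\Gamma$ be a loopless directed multigraph on $[k]$,
with arcs labelled by $[n]$, such that at least two arcs leave each
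nonempty proper subset of $[k]$. For $t\in[k]$, a \emph{$t$-cycle} is a
directed cycle with vertex set $[k]\setminus\{t\}$. If $t$ is not an end
of the arc $i$, let $N(i,t)$ be the number of $t$-cycles whose largest
arc is $i$.

\begin{lemma}\label{lem:graph}
We have $\ell_s(n,n-k)\geq\prod_{i,t}\,(1+N(i,t))$.
\end{lemma}
\noindent\emph{Proof:} We work in the space $Y$ of vectors of $\R^k$ with
coordinate sum $0$. Take real numbers $\beta_{i,t}$ that are linearly
independent over $\Q$, and a small $\eps>0$. To the arc $i$ from $a$ to
$b$ attach the vector
$$g_i=e_a-e_b+\eps\sum_{t\neq a,b}\beta_{i,t}(e_t-e_a).$$
A nonzero linear form on $Y$ is given by a nonconstant function on $[k]$.
When $\eps=0$, the form is positive on the vectors of the arcs that leave
the set where this function is maximal. So the hypothesis of G2 holds for
$\eps=0$, and by compactness for small $\eps$.

For a $t$-cycle $C$ put $\beta(C)=\sum_{i\in C}\beta_{i,t}\neq 0$, and
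let $j$ be an arc entering $t$. When $\eps=0$, the $k$ vectors of
$C\cup\{j\}$ span $Y$, and their dependence has coefficient $1$ on $C$
and $0$ on $j$. For small $\eps$ the coefficients on $C$ are $1+O(\eps)$.
The $t$th coordinate of $g_i$ is $\eps\beta_{i,t}$ for $i\in C$, and that
of $g_j$ is $-1$. So the coefficient on $j$ is $\eps\beta(C)+O(\eps^2)$.
Hence the complement of $C\cup\{j\}$ is a facet if and only if
$\beta(C)>0$. This remains true after a much smaller generic perturbation
that makes the polytope simplicial. The labelled type thus determines the
signs of all the $\beta(C)$.

Now choose the $\beta_{i,t}$ one at a time, by increasing $i$, as in the
insertion argument of~\cite{gp}. The $t$-cycles $C$ with largest arc $i$
give $N(i,t)$ distinct numbers
$-\sum_{i'\in C\setminus\{i\}}\beta_{i',t}$, which are already fixed. They
cut $\R$ into $1+N(i,t)$ intervals. We can choose $\beta_{i,t}$ in any of
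them while keeping linear independence, and different intervals give
different signs. $\Box$

\subsection{The two bounds}
\begin{proposition}\label{prop:few}
For fixed $k\geq 4$,
$$\ell_s(n,n-k)\geq n^{(k-2)^2n}e^{-O(n)}\quad\mbox{and}\quad
c(n,n-k)\leq n^{((k-2)^2-1)n}e^{O(n)}.$$
\end{proposition}
\noindent\emph{Proof:} Let the arcs $1,2,\ldots,n$ run periodically
through the $\kappa=k(k-1)$ ordered pairs of distinct vertices. Fixing the
vertex sequence of a $t$-cycle through the arc $i$ and varying its other
$k-2$ arcs, we get
$$1+N(i,t)\geq 1+\lfloor(i-1)/\kappa\rfloor^{k-2}\geq(i/3\kappa)^{k-2}.$$
There are $k-2$ values of $t$ for each $i$, so Lemma~\ref{lem:graph}
gives the lower bound.

For the upper bound put $s=k-2$. The nonzero vectors of a Gale diagram
lie on $p\leq n$ distinct lines. These meet a generic affine hyperplane
in $p$ distinct points $z_1,\ldots,z_p$ that span it, and we identify the
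hyperplane with $\R^s$. The \emph{order type} of these points is the list
of signs of the determinants formed by the vectors $(1,z_i)$. By G1, the
unlabelled type of the polytope is determined by this order type, up to
relabelling, and by the numbers of vectors on the $2p$ half-lines. There
are $e^{O(n)}$ choices for these numbers. By B1, there are at most
$p^{s^2p}e^{O(p)}$ labelled order types.

A relabelling that preserves an order type acts on the face lattice of
the zonotope $\sum_i[-1,1]\,(1,z_i)$, see~\cite[Sect.~2.2]{om}. This
action is faithful because no two generators are parallel. The zonotope
has $p^{O(1)}$ flags, so by F1 there are $p^{O(1)}$ such relabellings.
Hence there are at most $p^{s^2p}e^{O(p)}/p!$ order types up to
relabelling. Summing over $p\leq n$ gives the bound. $\Box$

\section{Construction of polytopes in fixed dimension}\label{sec:lower}
In Sections~\ref{sec:lower} to~\ref{sec:enum}, the dimension $d\geq 4$ is
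fixed, $h=\lfloor d/2\rfloor\geq 2$, and $n$ is large.

\begin{proposition}\label{prop:lower}
We have $\ell_s(n,d)\geq n^{(h+d(h-1))n}e^{-O(n\ln\ln n)}$.
\end{proposition}

By polarity, it suffices to construct simple polytopes with $n$ labelled
facets. We start from a base with $O(n/\ln n)$ facets and add the others
in one batch. This device is familiar for order types,
see~\cite{tropical} and the references there.

\subsection{A lemma on assignments}
The next lemma is a known fact on generic transportation problems, or on
tropical hyperplane arrangements~\cite{ds}.

\begin{lemma}\label{lem:transport}
Let $(c_{i,v})$ be a real matrix with $N$ columns. Suppose that
$\sum_{t=1}^s(c_{i_t,v^t}-c_{i_{t+1},v^t})\neq 0$ for all $s\geq 2$, all
distinct rows $i_1,\ldots,i_s$ and all distinct columns $v^1,\ldots,v^s$,
where $i_{s+1}=i_1$. Let the $N_i$ be positive integers with sum $N$.
Then there are reals $\alpha_i$ such that, for each column $v$, a unique
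row maximizes $\alpha_i+c_{i,v}$, and row $i$ does so for exactly $N_i$
columns.
\end{lemma}
\noindent\emph{Proof:} Among the maps $\pi$ from columns to rows with
fibres of sizes $N_i$, take one that maximizes $\sum_vc_{\pi(v),v}$. For
each $v$ and each $i\neq\pi(v)$, draw an arc from $\pi(v)$ to $i$ of
length $c_{\pi(v),v}-c_{i,v}$. Each directed cycle has nonnegative length
by maximality, hence positive length by hypothesis. Decrease all lengths
slightly, keeping the cycles positive, and let $\alpha_i$ be the distance
from a fixed row to $i$. Then
$\alpha_i-\alpha_{\pi(v)}<c_{\pi(v),v}-c_{i,v}$ for all $i\neq\pi(v)$.
$\Box$

\subsection{The base polytope}
Write $d=d_1+\cdots+d_h$ with $d_l\in\{2,3\}$. Put
$m=\lfloor n/\ln n\rfloor$ and $L=\lceil n/m\rceil$. Let
$B_l\subset\R^{d_l}$ be a polygon, or a prism over a polygon, with $O(m)$
facets. We choose it with the origin as a vertex, and with a set $U_l$ of
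$m$ other vertices such that no two members of $U_l\cup\{0\}$ are
adjacent. Let $C_l$ be obtained from the tangent cone of $B_l$ at $0$ by
$m$ successive vertex truncations, and let $X_l$ be a set of $m$ vertices
of $C_l$. For small $\eps>0$, the polytope $B_l\cap\eps C_l$ is $B_l$
with the same truncations performed near $0$. So
$$Q_\eps=\prod_{l=1}^h(B_l\cap\eps C_l)$$
is a simple $d$-polytope with $O(m)$ facets, whose labelled type does not
depend on $\eps$. We will add $n'=n-O(m)$ inequalities, called
\emph{cuts}, so as to reach $n$ facets.

For $u\in U_l$, choose a linear form $\phi_u$ on $\R^{d_l}$ that is
greater than $1$ at $u$ and less than $1$ at all other vertices of $B_l$.
These conditions are open. So we may take the coefficients of all the
$\phi_u$ linearly independent over the field generated by the coordinates
of the points of $X_1,\ldots,X_h$. Each of the $d_l$ edges $E$ of $B_l$
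at $u$ contains one point $p_E$ with $\phi_u(p_E)=1$. These $d_l$ points
form a basis of $\R^{d_l}$.

\subsection{The rough position of the cuts}
A \emph{schedule} assigns to each $i\in[n']$ a tuple
$(u_1(i),\ldots,u_h(i))\in U_1\times\cdots\times U_h$, subject to two
conditions. Each set $I_u=\{i:u_l(i)=u\}$, for $u\in U_l$, has at most
$2L$ elements. The tuples of two different indices agree in at most one
coordinate.

When the $u_l(i)$ are chosen one at a time, the first condition excludes
at most $m/2$ values and the second at most $2hL$. So there are at least
$(m/4)^{hn'}$ schedules.

\subsection{The fine position of the cuts}
Fix a schedule, and let $u\in U_l$ with $I_u\neq\emptyset$. For
$i\in I_u$, and for each of the $N=m^{h-1}$ points
$v\in\prod_{l'\neq l}X_{l'}$, put
$$c_{i,v}=\sum_{l'\neq l}\phi_{u_{l'}(i)}(v_{l'}).$$
A sum as in Lemma~\ref{lem:transport} equals
$\sum_t\sum_{l'\neq l}\phi_{u_{l'}(i_t)}(v^t_{l'}-v^{t-1}_{l'})$, where
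$v^0=v^s$. By the second condition on schedules, the vertices
$u_{l'}(i_t)$ that occur here are all different. Since $v^t\neq v^{t-1}$,
the sum is nonzero.

For each edge $E$ at $u$, choose positive integers
$(N_{i,E})_{i\in I_u}$ with sum $N$, and let $(\alpha_{i,E})_{i\in I_u}$
be given by Lemma~\ref{lem:transport}. Let $\psi_{i,l}$ be the linear
form on $\R^{d_l}$ with $\psi_{i,l}(p_E)=\alpha_{i,E}$ for all edges $E$
at $u_l(i)$. The $i$th cut is
$$\sum_{l=1}^h\left(\phi_{u_l(i)}+\eps\psi_{i,l}\right)(y_l)\leq 1.$$

\noindent\emph{Proof of Proposition~\ref{prop:lower}:} Take $\eps$ small.
For $u$, $E$ and $v$ as above, consider the edge of $Q_\eps$ on which
$y_l\in E$ and $y_{l'}=\eps v_{l'}$ for $l'\neq l$. The cuts outside
$I_u$ are strictly satisfied on this edge. Writing
$y_l=p_E+\eps z(u-p_E)$, a cut $i\in I_u$ becomes
$$z\leq-\frac{\alpha_{i,E}+c_{i,v}}{\phi_u(u)-1}+O(\eps).$$
So the edge is shortened by the unique cut that maximizes
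$\alpha_{i,E}+c_{i,v}$, and it meets no other cut in the final polytope.
At its new end exactly $d$ inequalities are tight. As $N_{i,E}\geq 1$,
every cut defines a facet.

Every facet of $Q_\eps$ survives. Indeed, it has a vertex with one
component $y_l$ outside $U_l$ and all other components of size $O(\eps)$,
and all cuts are strict there. A small generic translation of the
hyperplanes now makes the polytope simple and preserves these properties.

For each $(E,v)$, the labelled type shows which cut meets the $d-1$
facets of $Q_\eps$ containing the corresponding edge. So it determines
the schedule and all the $N_{i,E}$. For a given edge $E$ at $u$, these
integers can be chosen in
$\binom{N-1}{|I_u|-1}\geq(N/2L)^{|I_u|-1}$ ways. For each $l$, the sum of
$|I_u|-1$ over the nonempty sets $I_u$ with $u\in U_l$ is at least
$n'-m$. Therefore
$$\ell_s(n,d)\geq(m/4)^{hn'}\left(m^{h-1}/2L\right)^{d(n'-m)}
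=n^{(h+d(h-1))n}e^{-O(n\ln\ln n)}.\quad\Box$$

\section{Method of enumeration in fixed dimension}\label{sec:method}
\subsection{Certificates}
Put $D=dn$. For a $(d+1)$-subset $T$ of $[n]$, let $\Delta_T$ be the
determinant with rows $(1,x_i)$, $i\in T$. It is a polynomial of degree
$d$ in the $D$ coordinates. For a labelled type $P$, let
$E_P\subset\mathbf{C}^D$ be the common zero set of the $\Delta_T$ with
$T$ contained in a facet. If $x$ realizes $P$ and $G$ is a facet, let
$\delta_{G,j}(x)$ be the distance from $x_j$ to the hyperplane of $G$.

A \emph{certificate} is a tuple $(V,I,I_0,q)$ for which there is a
realization $x$ of some type $P$, called a \emph{witness}, with the
following properties.
\begin{description}
\item[C1:] $V$ is an irreducible component of $E_P$, and every $\Delta_T$
that vanishes on $V$ vanishes at $x$.
\item[C2:] $I$ is a set of at most $\dim V$ pairs $(G,j)$, where $G$ is a
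facet of $P$ and $j\notin G$. The subset $I_0\subset I$ contains exactly
one pair for each facet that occurs in $I$.
\item[C3:] $q$ assigns a power of two $q_{G,j}\geq 1$ to each
$(G,j)\in I_0$. The number of $i\notin G$ with
$\delta_{G,i}(x)\leq\delta_{G,j}(x)$ lies in $[q_{G,j},2q_{G,j})$.
\end{description}
The \emph{weight} of the certificate is $\prod_{(G,j)\in I_0}1/q_{G,j}$.
We write $\mathcal{W}(n,d)$ for the total weight of all certificates.

\subsection{Reduction to certificates}
To count sign patterns, one classically pushes a point against perturbed
hypersurfaces until it can go no further, see~\cite{warren}. We do this
with random thresholds. A vertex with many other vertices closer to a
facet is then unlikely to be the one that stops the motion, and the
weight accounts for this.

\begin{proposition}\label{prop:reduce}
We have $\ell(n,d)\leq e^{O(n)}\,\mathcal{W}(n,d)$.
\end{proposition}
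\noindent\emph{Proof:} For all $G\subset[n]$ and $j\notin G$, fix numbers
$\theta_{G,j}\in(0,1)$ that are algebraically independent over $\Q$. Let
the $u_{G,j}$ be independent and uniform in $[n]$, and define the
\emph{thresholds} $w_{G,j}=u_{G,j}+\theta_{G,j}$. They are algebraically
independent for every outcome.

Let $K_P$ be the set of realizations $x$ of $P$ with
$\delta_{G,j}(x)\geq w_{G,j}$ for all facets $G$ and all $j\notin G$. It
is nonempty, since realizations can be dilated. It is also closed: along
a convergent sequence we may assume that the facet hyperplanes converge,
and Lemma~\ref{lem:recognize} applies to the limit.

For a $d$-subset $F$ of $[n]$, let $g_F$ be the Gram determinant of the
differences between the points of $F$ and its first point. If $x$
realizes $P$ and $F$ lies in a facet $G$, then
$\Delta_{F\cup\{j\}}^2=\delta_{G,j}^2\,g_F$ at $x$ for $j\notin G$. Given
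$V$ and $I$, define $Z(V,I)\subset\R^D$ by the equations
$$\begin{array}{ll}
\Delta_T=0&\mbox{for all $\Delta_T$ that vanish on $V$},\\[2pt]
\Delta_{F\cup\{j\}}^2=w_{G,j}^2\,g_F&\mbox{for all $(G,j)\in I$ and all
$d$-subsets $F$ of $G$}.
\end{array}$$
By B2, this set has $e^{O(n)}$ components. Choose a
\emph{representative} in each, depending only on $V$, $I$ and the
thresholds of the pairs in $I$.

Say that a certificate $(V,I,I_0,q)$ \emph{accepts} a representative $y$
of $Z(V,I)$ if the following holds. The point $y$ is a witness, it lies
in $K_P$ for the type $P$ that it realizes, and each pair of $I_0$ has
the smallest threshold among the pairs of $I$ with the same facet.

\paragraph{Every type has an accepted realization.}
Take $x\in K_P$ such that the set $I$ of pairs with
$\delta_{G,j}(x)=w_{G,j}$ is as large as possible. Let $V$ be an
irreducible component of $E_P$ containing $x$. The numbers $w_{G,j}^2$,
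for $(G,j)\in I$, lie in the field generated by the coordinates of $x$.
As $V$ is defined over the algebraic numbers, $|I|\leq\dim V$.

The set $K_P\cap Z(V,I)$ contains $x$ and is closed. We check that it is
open in $Z(V,I)$. Let $y$ belong to it and let $y'\in Z(V,I)$ be close to
$y$. Since $y'\in E_P$, each facet of $P$ spans a hyperplane at $y'$,
close to the one at $y$. So $y'$ realizes $P$ by
Lemma~\ref{lem:recognize}. The inequalities in $I$ are tight at $y'$. The
others are strict at $y$, by maximality of $|I|$, and hence at $y'$.

It follows that $K_P$ contains a component of $Z(V,I)$, and thus a
representative $y$. Define $I_0$ by the smallest thresholds and $q$ by C3
at $y$. This gives a certificate that accepts $y$.

\paragraph{Few representatives are accepted on average.}
Fix a certificate and condition on the $u_{G,j}$ with $(G,j)\in I$. This
fixes the representatives. Let $y$ be one that is a witness, and suppose
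that the pairs of $I_0$ have the smallest thresholds. For $(G,j)\in I_0$,
there are at least $q_{G,j}-1$ indices $i\notin G\cup\{j\}$ with
$\delta_{G,i}(y)\leq\delta_{G,j}(y)=w_{G,j}$. None of these pairs $(G,i)$
is in $I$, since its threshold would be smaller than $w_{G,j}$. For $y$
to lie in $K_P$, each of them must have $u_{G,i}\leq u_{G,j}$. So $y$ is
accepted with conditional probability at most
$\prod_{I_0}(u_{G,j}/n)^{q_{G,j}-1}$. Now
$$\frac1n\sum_{u=1}^n(u/n)^{q-1}\leq\frac1q+\frac1n\leq\frac2q
\qquad(1\leq q\leq n).$$
Hence the expected number of representatives accepted by a certificate is
at most $e^{O(n)}$ times its weight. For every outcome, the total number
of acceptances is at least $\ell(n,d)$. $\Box$

\section{Enumeration of certificates}\label{sec:enum}
This section proves the following estimate. We put $\lambda=\ln n$.

\begin{proposition}\label{prop:weight}
We have $\mathcal{W}(n,d)\leq n^{(h+d(h-1))n}e^{O(n\ln\ln n)}$.
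\end{proposition}

\subsection{Placing labels in half-spaces}
Let $H_1,\ldots,H_N$ be open half-spaces of $\R^d$, where $N=O(n)$. We
allow $H_t=\R^d$. The \emph{pattern} of a point $y$ is the set
$\{t:y\in H_t\}$.

\begin{lemma}\label{lem:shallow}
\emph{(Clarkson and Shor~\cite{cs})} There are $O(n^h(s+2)^d)$ patterns
of size at most $s$.
\end{lemma}
\noindent\emph{Proof:} We may discard the $H_t$ equal to $\R^d$ and
assume $N\geq d$. Choose one point for each pattern. Shrink and perturb
the half-spaces so that their boundaries are in general position and miss
these points, without changing their patterns. A cell covered at most $s$
times has a vertex covered at most $s$ times, and each vertex is incident
to $2^d$ cells. Keep each half-space independently with probability
$p=1/(s+2)$. Such a vertex becomes a vertex of the uncovered polyhedron
with probability at least $p^d(1-p)^s\geq p^d/e$. This polyhedron has
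$O(n^h)$ vertices by F2. $\Box$

\begin{lemma}\label{lem:place}
Let $m_1,\ldots,m_N$ be positive integers. Consider the sequences
$(i_1,\ldots,i_N)\in[n]^N$ for which there are points $x_1,\ldots,x_n$
such that, for every $t$, the half-space $H_t$ contains $x_{i_t}$ and
contains $x_i$ for at most $m_t$ indices $i$. There are at most
$n^{hn}e^{O(n)}\prod_tm_t$ such sequences.
\end{lemma}
\noindent\emph{Proof:} We use the hash functions of~\cite{fks}. Fix a
prime $p$ with $n<p\leq 2n$. For $a$ uniform in $[p-1]$, put
$\chi_t(i)=(ai\bmod p)\bmod m_t$. If $i\neq i'$ and
$\chi_t(i)=\chi_t(i')$, then $a(i-i')$ is congruent modulo $p$ to a
nonzero multiple of $m_t$ of absolute value less than $p$. This has
probability at most $2/m_t$. So, given the sequence and the points, there
is an $a$ for which the sets
$$J_i=\{t:\ x_i\in H_t,\ \chi_t(i)=\chi_t(i_t)\}$$
satisfy $\sum_i|J_i|\leq 3N$.

Record $a$, the values $\chi_t(i_t)$ and the sizes $|J_i|$. This leaves
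$e^{O(n)}\prod_tm_t$ possibilities. For each $i$, the subfamily of the
$H_t$ with $\chi_t(i)=\chi_t(i_t)$ is now known, and $J_i$ is a pattern
for this subfamily. By Lemma~\ref{lem:shallow}, the sets $J_i$ can be
chosen in $\prod_iO(n^h(|J_i|+2)^d)=n^{hn}e^{O(n)}$ ways. Finally, the
pairs $(i_t,t)$ form a subset of the at most $3N$ pairs $(i,t)$ with
$t\in J_i$. $\Box$

\subsection{Triangulated normal fans}
Let $x$ be a realization. For a nonempty set $W\subset[n]$ and
$a\in\R^d$, put
$$M_W(a)=\max_{i\in W}\langle a,x_i\rangle,\qquad
H(W,a)=\{y:\langle a,y\rangle>M_W(a)\}.$$
We set $H(\emptyset,a)=\R^d$. If $M_W$ is linear on a simplicial cone
containing $a$, then
\begin{equation}\label{eq:cover}
H(W,a)\subset\bigcup_bH(W,b),
\end{equation}
where $b$ runs over the rays of the cone.

Let $\sigma$ be a $d$-dimensional simplicial cone. The cones
$\sigma_i=\{a\in\sigma:\langle a,x_i\rangle=M_W(a)\}$, for $i\in W$, and
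their faces subdivide $\sigma$. Triangulate this subdivision by pulling
its rays in some order, and let $\mathcal{T}(\sigma,W)$ be the set of
nonzero cones obtained. For $\tau\in\mathcal{T}(\sigma,W)$ put
$\Phi_\tau=\{i\in W:\tau\subset\sigma_i\}$. This nonempty set consists of
the maximizers in $W$ of any direction in the relative interior of
$\tau$.

\begin{lemma}\label{lem:fan}
We have $\sum_{\tau\in\mathcal{T}(\sigma,W)}|\Phi_\tau|=O(|W|^h)$.
\end{lemma}
\noindent\emph{Proof:} The sum counts the pairs $(i,\tau)$ with
$\tau\subset\sigma_i$. A pulling triangulation has at most one maximal
simplex per flag. So it suffices to bound the total number of flags of
the nonzero cones $\sigma_i$. These are projections of faces of the
epigraph of $M_W$ over $\sigma$, which is a cone over a $d$-polytope with
at most $|W|+d$ facets. The $d$-dimensional $\sigma_i$ come from distinct
facets, since the points $x_i$ are distinct. By F2 they have $O(|W|^h)$
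flags in all. Each other $\sigma_i$ is a cone over a polytope of
dimension at most $d-2$ with at most $|W|+d$ facets, and has
$O(|W|^{h-1})$ flags. $\Box$

\subsection{The frame of a realization}
A \emph{trace} of $x$ is the set of labels of its points in some
half-space. There are $O(n^d)$ traces. We choose sets
$R_{m,\nu}\subset[n]$, called \emph{samples}, for all powers of two
$1\leq m<2n$ and all integers $1\leq\nu\leq\lambda$, with the following
properties.
\begin{description}
\item[S1:] $|R_{m,\nu}|\leq 2n/(m\lambda^2)+\lambda^2$.
\item[S2:] Each trace of size at most $m$ is disjoint from $R_{m,\nu}$
for some $\nu$.
\item[S3:] Each trace $A$ satisfies
$|A|\leq m\lambda^4(|A\cap R_{m,\nu}|+1)$ for all $m$ and $\nu$.
\end{description}
To see that they exist, put each label in $R_{m,\nu}$ independently with
probability $1/(m\lambda^2)$. By Chernoff's bounds, each instance of S1
or S3 fails with probability $e^{-\Omega(\lambda^2)}$. Each instance of
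S2 fails with probability at most $\lambda^{-2\lfloor\lambda\rfloor}$.
There are only $n^{O(1)}$ instances.

Let $S$ be the union of the samples. It is nonempty by S3, and by S1 the
total size of the samples is $O(n/\lambda)$. By S3, a half-space
$H(R_{m,\nu},b)$ contains at most $m\lambda^4$ of the points, and a
half-space $H(S,b)$ contains at most $\lambda^4$.

\paragraph{Coarse cones and fine cones.}
The \emph{coarse cones} of a sample $R=R_{m,\nu}$ are the $d$-dimensional
members of $\mathcal{T}(O,R)$, where $O$ runs over the $2^d$ orthants. If
$R$ is empty, they are the orthants. For a coarse cone $\sigma$, let
$W_\sigma$ consist of the $i\in S$ with $x_i\in H(R,b)$ for some ray $b$
of $\sigma$, together with, if $R\neq\emptyset$, the first element of $R$
that attains $M_R$ on all of $\sigma$. By~(\ref{eq:cover}),
$M_{W_\sigma}=M_S$ on $\sigma$. The \emph{fine cones} of $\sigma$ are the
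members of $\mathcal{T}(\sigma,W_\sigma)$.

By S1 and Lemma~\ref{lem:fan}, the sample $R_{m,\nu}$ has at most
$(n/m)^h\lambda^{O(1)}$ coarse cones. Each has
$|W_\sigma|\leq dm\lambda^4+1$. Applying Lemma~\ref{lem:fan} again, we
obtain
\begin{equation}\label{eq:cones}
\sum_{m,\nu}\ \sum_{\sigma}\ \sum_{\tau}|\Phi_\tau|\leq n^h\lambda^{O(1)}.
\end{equation}

\paragraph{A finite description of the cones.}
Let $\Lambda_0$ be the list of the formal vectors $\pm e_l$ and
$x_i-x_{i'}$, with $i,i'\in S$. Obtain $\Lambda_{t+1}$ from $\Lambda_t$
by appending the cross products of all ordered $(d-1)$-tuples from
$\Lambda_t$. The rays of coarse cones are generated by members of
$\Lambda_1$. So their facets have normals in $\Lambda_2$, and the rays of
fine cones are generated by members of $\Lambda_3$. We name each ray by
its first generator in $\Lambda_3$, and always pull the rays in this
order.

The \emph{frame} consists of the samples and of the signs of
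\begin{itemize}
\item the scalar products of two members of $\Lambda_3$;
\item the determinants of $d$ members of $\Lambda_3$;
\item the determinants of the coefficient vectors of any $d+1$ of the
affine functions $y\mapsto 1$ and $y\mapsto\langle b,y-x_i\rangle$, where
$b\in\Lambda_3$ and $i\in S$.
\end{itemize}
These are $n^{O(1)}$ polynomials of bounded degree in $O(n/\lambda)$
variables. The samples can be chosen in $e^{O(n)}$ ways. So by B1 there
are $e^{O(n)}$ frames.

The signs of the first kind determine which named rays lie in each cone
of our subdivisions, and on which of its defining hyperplanes. They
therefore determine the face lattices, the pulling triangulations and the
sets $W_\sigma$ and $\Phi_\tau$. The signs of the second kind determine
which subsets of $S$ are affinely independent. The signs of the third
kind determine the patterns of any family of half-spaces $H(R,b)$ and
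$H(S,b)$, with $R$ a sample and $b\in\Lambda_3$. Indeed, the signs of the
maximal minors of a spanning family of vectors determine its
covectors~\cite[Sect.~3.5]{om}.

\subsection{The equations of a certificate}
For each certificate $(V,I,I_0,q)$ we fix a witness $x$, of type $P$, and
a frame of $x$. For each facet $G$, extend the lexicographically first
affine basis of $G\cap S$ to an affine basis $F_G$ of $G$. By C1,
\begin{equation}\label{eq:recover}
G=F_G\cup\{i\notin F_G:\ \Delta_{F_G\cup\{i\}}\mbox{ vanishes on }V\}.
\end{equation}

\begin{lemma}\label{lem:equations}
There is a set $J$ of at most $D-|I|$ pairs $(G,j)$, with
$j\in G\setminus F_G$, such that $V$ belongs to a list of at most $d^D$
varieties that depends only on the unordered family of sets
$F_G\cup\{j\}$, $(G,j)\in J$.
\end{lemma}
\noindent\emph{Proof:} Order the $\Delta_T$ lexicographically. Call
$\Delta_{F_G\cup\{j\}}$ \emph{allowed} if $j\in G\setminus F_G$. Start
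from $V_0=\mathbf{C}^D$. As long as some allowed polynomial does not
vanish on $V_t$, take the first one, intersect $V_t$ with its zero set,
and let $V_{t+1}$ be an irreducible component that contains $V$. The
dimension drops at each step, so the process ends with some
$V_\rho\supset V$, where $\rho\leq D-\dim V\leq D-|I|$.

By~(\ref{eq:recover}), each $F_G$ is affinely independent at a generic
point of $V$, and hence at a generic point of $V_\rho$. All allowed
polynomials vanish at such a point, so it lies in $E_P$. Thus
$V_\rho\subset E_P$, which forces $V_\rho=V$. The chosen polynomials
appear in increasing order, so their set determines their sequence. By
B3, this sequence leaves at most $d^\rho$ possibilities for $V_\rho$.
$\Box$

\medskip
We put $q_{G,j}=1$ for $(G,j)\in J$.

\begin{lemma}\label{lem:address}
For each $(G,j)\in I_0\cup J$, there are a sample $R$, a coarse cone
$\sigma$ of $R$ and a fine cone $\tau$ of $\sigma$ with the following
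properties.
\begin{description}
\item[A1:] $G\cap S$ is either empty or equal to $\Phi_\tau$.
\item[A2:] For each $i\in F_G\setminus S$, there is a ray $b$ of $\tau$
with $x_i\in H(S,b)$.
\item[A3:] There is a ray $b$ of $\sigma$ such that $H(R,b)$ contains
$x_j$ and contains at most $12\lambda^8|\Phi_\tau|\,q_{G,j}$ of the
points.
\end{description}
\end{lemma}
\noindent\emph{Proof:} Let $a$ be an outer normal of $G$, and consider
the trace $A=\{i:\langle a,x_i\rangle\geq\langle a,x_j\rangle\}$. It
contains $G$ and $j$, and $|A|\leq|G|+2q_{G,j}$ by C3. Let $m$ be the
least power of two with $m\geq|A|$, so that $m\leq 6|G|q_{G,j}$. By S2,
some $R=R_{m,\nu}$ is disjoint from $A$. The points of $A$ then lie in
$H(R,a)$.

Take an affine function equal to $0$ on $F_G\cap S$ and to $1$ on
$F_G\setminus S$. It vanishes on all of $G\cap S$. Obtain $a'$ by adding
a small positive multiple of its gradient to $a$. The points of $A$ still
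lie in $H(R,a')$, and those of $F_G\setminus S$ lie in $H(S,a')$. If
$G\cap S$ is nonempty, it is the set of maximizers of $a'$ in $S$.

Let $\sigma$ be a coarse cone of $R$ containing $a'$, and let $\tau$ be
the fine cone of $\sigma$ with $a'$ in its relative interior.
By~(\ref{eq:cover}), each point of $A$ lies in $H(R,b)$ for some ray $b$
of $\sigma$. In particular $G\cap S\subset W_\sigma$, which gives A1.
Since $M_S$ is linear on $\tau$, (\ref{eq:cover}) also gives A2. Finally
$G$ is a trace, so S3 yields
$|G|\leq\lambda^4(|G\cap S|+1)\leq 2\lambda^4|\Phi_\tau|$. Hence
$m\lambda^4\leq 12\lambda^8|\Phi_\tau|q_{G,j}$, which gives A3. $\Box$

\subsection{Total weight of the certificates}
The \emph{address} of a pair $(G,j)\in I_0\cup J$ records the indices
$m,\nu$ of $R$, the cones $\sigma$ and $\tau$, the number $q_{G,j}$,
whether the pair is in $I_0$ or in $J$, whether $G\cap S$ is empty, and
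the list of rays used in A2 and A3. It does not record the labels of
$F_G\setminus S$ or the label $j$. Instead it has one \emph{slot} for
each of them. A slot carries the corresponding half-space and a
\emph{capacity}, which bounds the number of points in it. The capacity is
$\lfloor\lambda^4\rfloor$ in A2 and
$\lfloor 12\lambda^8|\Phi_\tau|q_{G,j}\rfloor$ in A3.

The product of the capacities of an address $\alpha$, divided by its
number $q_{G,j}$, is at most
$$\omega(\alpha):=12\lambda^{4d+8}|\Phi_\tau|.$$
In a given frame there are $O(\lambda)$ possible addresses for each
choice of $(m,\nu,\sigma,\tau)$. By~(\ref{eq:cones}), and since
$|\Phi_\tau|\leq n\leq n^{h-1}$, there is a constant $C\geq 0$ such that
$\xi=n^{h-1}\lambda^C$ satisfies
$$\omega(\alpha)\leq\xi/2\quad\mbox{for all }\alpha,\qquad
\sum_\alpha\omega(\alpha)\leq n\xi.$$
As $1/(1-t)\leq 4^t$ for $0\leq t\leq 1/2$, the sum over all multisets of
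$s$ addresses satisfies
\begin{equation}\label{eq:multisets}
\sum_{\{\alpha_1,\ldots,\alpha_s\}}\omega(\alpha_1)\cdots\omega(\alpha_s)
\leq\xi^s\prod_\alpha\frac{1}{1-\omega(\alpha)/\xi}\leq 4^n\xi^s.
\end{equation}

\noindent\emph{Proof of Proposition~\ref{prop:weight}:} Put
$s=|I_0|+|J|$ and $s'=|I\setminus I_0|$, so that $s+s'\leq D$. We
describe a certificate in five steps.
\begin{enumerate}
\item Give the frame and the numbers $s,s'$. There are $e^{O(n)}$
possibilities.
\item Give the multiset of the addresses of $I_0\cup J$, listed in a
fixed order. This determines the weight of the certificate.
\item Give the labels that fill the slots, of which there are at most
$(d+1)D$. The frame determines the patterns of their half-spaces, so we
may apply Lemma~\ref{lem:place} to the half-spaces of any one realization
with this frame. The number of possibilities, multiplied by the weight,
is at most $n^{hn}e^{O(n)}\omega(\alpha_1)\cdots\omega(\alpha_s)$.
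\item By A1, the frame and the address determine $F_G\cap S$. So $F_G$
and $j$ are now known for each pair of $I_0\cup J$. Give $V$, in at most
$d^D$ ways by Lemma~\ref{lem:equations}. Then~(\ref{eq:recover}) recovers
the facets $G$, and hence $I_0$ and $q$.
\item Give $I\setminus I_0$. Its pairs use only facets that occur in
$I_0$, so there are at most
$\binom{Dn}{s'}\leq n^{s'}(1+1/n)^{Dn}\leq e^D\xi^{s'}$ possibilities.
\end{enumerate}
Summing with~(\ref{eq:multisets}), we obtain
$\mathcal{W}(n,d)\leq n^{hn}e^{O(n)}\xi^{D}$. As
$\xi^D=n^{d(h-1)n}e^{O(n\ln\ln n)}$, this is the required bound. $\Box$

\section{Proof of Theorem~\ref{theo:main}}
We have $\ell_s/n!\leq c_s\leq c$ and $\ell_s\leq\ell\leq n!\,c$. So in
each part it suffices to have the lower bound for $\ell_s$ and the upper
bound for $c$.

For part~(i), both are given by Proposition~\ref{prop:few}, since
$(k-2)^2-1=(k-1)(k-3)$ and $n=d+k$.

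For part~(ii), the lower bound is Proposition~\ref{prop:lower}. By F1 and
F2, a $d$-polytope with $n$ vertices has $O(n^h)$ automorphisms, so
$c(n,d)=O(n^h\ell(n,d)/n!)$. Propositions~\ref{prop:reduce}
and~\ref{prop:weight} now give the upper bound, since
$h+d(h-1)-1=(d+1)(h-1)$. $\Box$

\section{Asymptotic enumeration in the whole range}\label{sec:range}
This section proves Theorem~\ref{theo:range}. We put $k=n-d$, and all
implied constants are absolute.

\begin{lemma}\label{lem:smalld}
If $d$ is sufficiently large and $n\geq 2d$, then
$\ln\ell(n,d)=\Omega(d^2n\ln(n/d))$.
\end{lemma}
\noindent\emph{Proof:} We count polytopes with $n$ labelled facets. Put
$s=\lfloor d/8\rfloor$, $s'=d-2s-2$ and $m=\lfloor 2n/d\rfloor$. Let $B$
be the product of $s$ polygons with $m$ edges each, and let $B'$ be an
$s'$-simplex. Then $B\times B'$ has at most $3n/4$ facets. Write the
number of remaining labels as $M+M'$, with $M\geq M'\geq n/8-1$, and let
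$B''$ be an $M$-gon.

Fix a linear form $f$ that takes distinct values on the $m^s$ vertices of
$B$. For $M'$ of the vertices $u$ of $B''$, take an affine function
$\phi_u$ that vanishes at $u$ and is positive on the rest of $B''$. Take
also an affine function $\theta_u$ on $B'$, whose value at each vertex
lies in one of the $m^s-1$ gaps between the values of $f$. For small
$\eps>0$, cut $B\times B'\times B''$ by the inequalities
$$\phi_u(y'')\geq\eps\,(f(y)-\theta_u(y')).$$
A vertex $(y,y',u)$ survives if and only if $f(y)<\theta_u(y')$. Each cut
removes a vertex that no other cut removes, so it defines a facet. Each
old facet survives, because it has points with $y''$ away from the
vertices of $B''$. The labelled type determines which vertices survive,
and hence the chosen gaps. So $\ell(n,d)\geq(m^s-1)^{(s'+1)M'}$, and
$m^s-1\geq(n/d)^s$. $\Box$

\begin{lemma}\label{lem:smallk}
If $k\geq 5$, $m\geq 8$ and $20km\leq n$, then
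$$\ln\ell(n,n-k)\geq(n-20km)(k-2)^2\ln(m/8).$$
\end{lemma}
\noindent\emph{Proof:} We apply Lemma~\ref{lem:graph}. Put
$b=\min(m,k-2)$, and split $\{3,\ldots,k\}$ into a sequence of blocks with
sizes in $[b,2b)$. Join any two vertices that lie in the same block or in
consecutive blocks, and join $1$ and $2$ to every vertex of every block.
Each of these connections consists of $\lceil m/b\rceil$ arcs in each
direction. This uses at most $k(6b+4)\cdot 2m/b\leq 20km$ arcs. At least
two of them leave each nonempty proper subset of $[k]$, because the
underlying graph contains $K_{2,k-2}$.

All remaining arcs get the largest labels and go from $1$ to $2$. Let $i$
be one of them and let $t\geq 3$. We complete $i$ to a $t$-cycle by
visiting the blocks in turn, each in any order, and omitting $t$. Hence
$$N(i,t)\geq\frac{1}{2b}\left(\frac mb\right)^{k-2}
\prod_{\mathrm{blocks}\ B}|B|!
\geq\frac{(m/e)^{k-2}}{2k}\geq(m/8)^{k-2}.\quad\Box$$

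\noindent\emph{Proof of Theorem~\ref{theo:range}:} Put
$r=\min(d+1,k-1)$, so that $|r-\mu|\leq 1$ and $r\leq n/2$. A type is
determined by the signs of the maximal minors of an $r\times n$ matrix,
given either by the vectors $(1,x_i)$ or by a Gale diagram. By B1,
\begin{equation}\label{eq:warren}
\ln c(n,d)\leq\ln\ell(n,d)\leq r^2n\ln(en/r)+5rn.
\end{equation}
Since $n/\mu\geq 2$, this is $O(\mu^2n\ln(n/\mu))$.

We turn to the lower bound, first for $\ell$ and for large $\mu$. If
$\mu=d$, it is Lemma~\ref{lem:smalld}. If $\mu=k$, put $\rho=n/k$.
Lemma~\ref{lem:smallk} with $m=\lfloor\rho/\ln\rho\rfloor$ gives
\begin{equation}\label{eq:sharp}
\ln\ell(n,n-k)\geq(1-o(1))(k-2)^2n\ln\rho
\qquad\mbox{as }\rho\to\infty,
\end{equation}
uniformly in $k\geq 5$. This settles the case where $\rho$ exceeds some
constant $\rho_0$. If $\rho\leq\rho_0$, taking pyramids shows that
$\ell(d+k,d)\geq\ell(2k,k)$, and $\ln\ell(2k,k)=\Omega(k^3)$ by
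Lemma~\ref{lem:smalld}.

Passing from $\ell$ to $c$ costs at most
$\ln n!\leq n\ln n\leq\mu n\ln(n/\mu)$ in the logarithm. This is absorbed
when $\mu$ exceeds some constant $\mu_0$. For $4\leq\mu\leq\mu_0$ and
large $n$, the lower bound follows from Theorem~\ref{theo:main}. In the
finitely many cases that remain, $c(n,d)\geq 2$.

For the last assertion we may pass to a subsequence on which $k$ is
constant or tends to infinity. The first case is
Theorem~\ref{theo:main}(i). The second follows from~(\ref{eq:warren})
and~(\ref{eq:sharp}), since $\ln n!\leq kn\ln(n/k)$ is then negligible.
$\Box$

\end{document}
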